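\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\title{Boundedness of polarised schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Matsusaka's big theorem to all projective schemes in characteristic zero, allowing nilpotents, embedded components, and components of different dimensions. A set of schemes with ample line bundles is bounded exactly when it has finitely many Hilbert polynomials and the two leading Hilbert coefficients of ideal sheaves are bounded from above. The second condition cannot be dropped even if the whole Hilbert function is fixed.

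As an application, the fibres of normal polarised degenerations with a given Hilbert polynomial form a bounded family, whether or not they are reduced.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All schemes are of finite type over an algebraically closed field $k$ of characteristic zero, unless another field is specified.\\

\textbf{Polarised schemes.}
A \emph{polarised scheme} $(X,L)$ is a projective scheme together with an ample line bundle. The first step in any moduli problem for such objects is to decide which sets of them are bounded. If $L$ is very ample, the answer comes from the theory of Hilbert schemes \cite{G61}, and for globally generated $L$ one has the methods of Kleiman \cite{Kl71}. If $L$ is only ample, the difficulty is to produce sections of a controlled power of $L$.

Matsusaka's big theorem \cite{M72} says that smooth polarised varieties with a given Hilbert polynomial are bounded, and Koll\'ar and Matsusaka \cite{KM83} showed that the two leading coefficients suffice. The theorem was extended to rational singularities in \cite{M86}. Koll\'ar \cite{Ko85} treated surfaces with arbitrary singularities and obtained results in dimension three; see \cite[3.5]{A94} for a summary. More recently, Birkar \cite{B23} proved strong results which allow Weil divisors as polarisations, but which restrict the singularities to those of the minimal model program. These results concern reduced schemes.

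Non-reduced schemes appear as soon as one takes limits or restricts to a base locus. For them the Hilbert polynomial is not enough. In Section 3 we give an unbounded set of irreducible polarised surfaces, without embedded points, which all have the same Hilbert \emph{function}. The purpose of this paper is to find the missing invariant, and to prove a boundedness theorem with no restriction on the dimension or on the scheme structure.

\bigskip

\textbf{A numerical criterion.}
For a coherent sheaf $\cF$ on a polarised scheme $(X,L)$, write
$$
P_\cF(m)=\chi(X,\cF\otimes L^m)=\sum_{j\ge 0} c_j(\cF)\frac{m^j}{j!},
$$
and put $c_{-1}(\cF)=0$. The dimension of $\cF$ is the dimension of its support.

\begin{thm}\label{t-main}
Let $P\in\Q[m]$ and $c\in\R$. Let $\mathcal{S}(P,c)$ be the set of polarised schemes $(X,L)$ such that
\begin{itemize}
\item $\chi(X,L^m)=P(m)$, and
\item $c_e(I)\le c$ and $c_{e-1}(I)\le c$ for every non-zero ideal sheaf $I\subseteq\OO_X$, where $e=\dim I$.
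\end{itemize}
Then $\mathcal{S}(P,c)$ is a bounded family. In particular, there is $m_0$ such that $L^m$ is very ample and has no higher cohomology for every $(X,L)\in \mathcal{S}(P,c)$ and every $m\ge m_0$.

Conversely, each bounded family of polarised schemes is contained in a finite union of sets $\mathcal{S}(P,c)$.
\end{thm}

The criterion is simpler for \emph{pure} schemes, that is, equidimensional schemes without embedded points. Define the slope of a sheaf $\cF$ of dimension $e\ge1$ by $\mu(\cF)=c_{e-1}(\cF)/c_e(\cF)$. If $\cF$ is pure, let $\mu_{\max}(\cF)$ be the largest slope of a non-zero subsheaf.

\begin{cor}\label{c-pure}
Let $P\in\Q[m]$ have degree $n\ge1$, and let $\mu\in\R$. The pure polarised schemes $(X,L)$ with Hilbert polynomial $P$ and $\mu_{\max}(\OO_X)\le\mu$ form a bounded family.
\end{cor}

This has the same shape as the boundedness theorems for sheaves of Maruyama, Simpson and Langer \cite{Ma81}, \cite{S94}, \cite{L04}. Those theorems start with a bounded ambient space, and here that is what has to be constructed. If $X$ is reduced and equidimensional, then $\mu_{\max}(\OO_X)\le\frac{n+1}{2}$ by Lemma \ref{l-slope-normal}, so only the Hilbert polynomial matters. The same is true for an important class of non-reduced schemes.

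\begin{cor}\label{c-deg}
Let $P\in\Q[m]$. Consider flat projective morphisms $f\colon\mathcal{X}\to T$ from a normal variety to a smooth curve, with an $f$-ample line bundle $\mathcal{L}$ whose Hilbert polynomial on the fibres is $P$. The scheme-theoretic closed fibres $(\mathcal{X}_t,\mathcal{L}_t)$ of all such morphisms form a bounded family.
\end{cor}

\bigskip

\textbf{Normal varieties and the method.}
The proof passes through the following statement, where two coefficients are enough.

\begin{thm}\label{t-normal}
Let $n\in\N$ and $v\in\R$. The normal polarised varieties $(X,L)$ of dimension $n$ with $L^n\le v$ and $K_X\cdot L^{n-1}\le v$ form a bounded family.
\end{thm}

Here $K_X$ need not be $\Q$-Cartier. A result of Birkar and Hacon on generalised pairs \cite[Lemma 6.6]{BH22}, which builds on \cite{B21}, gives a bounded resolution $Y\to X$. Sections of the pullback of $L^m$ can then be lifted from a thickened divisor $G\subset Y$. This reduction is familiar from Keel's theorem \cite{Ke99} and its treatment in \cite{CMM14}. It leaves us to bound the contraction of $G$ defined by $L$, which is a non-reduced scheme of smaller dimension. So nilpotents enter even the proof of Theorem \ref{t-normal}.

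The main tool is Proposition \ref{p-criterion}. Given a finite morphism $Y\to X$ with $Y$ bounded, we play two statements against each other. A bound on the lengths of the fibres over points of dimension $>d$ controls the Hilbert coefficients, down to degree $d$, of all $\OO_X$-submodules of $\OO_Y$. That control, together with the Hilbert polynomial of $X$, bounds the fibres over points of dimension $d$. We organise the argument with ultraproducts, as in \cite{DS84}, so our bounds are not effective. We make no claim in positive characteristic.

\section{Preliminaries}

Here we fix notation and state the known results on which the proofs depend. Varieties are irreducible and reduced, and sheaves are coherent. The dimension of a point is the dimension of its closure. The zero sheaf has dimension $-1$.

\subsection{Slopes}
On a polarised scheme $(X,L)$ we write $\cF(m)=\cF\otimes L^m$. A scheme which is finite over $X$ is always polarised by the pullback of $L$, so finite direct images preserve Hilbert polynomials. If $\dim\cF=e\ge0$, then $c_e(\cF)$ is a positive integer, called the \emph{degree} of $\cF$. If $e\ge1$, then $\mu(\cF(m))=\mu(\cF)+m$.

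A pure sheaf of positive dimension has a Harder--Narasimhan filtration with respect to $\mu$, with pure quotients \cite[\S1.6]{HL10}. Its largest and smallest slopes are $\mu_{\max}$ and $\mu_{\min}$.

If $X$ is a normal variety of dimension $n\ge1$ and $\cE$ is torsion-free of rank $r$, then
$$
c_n(\cE)=rL^n,\qquad c_{n-1}(\cE)=\Big(c_1(\cE)-\frac r2K_X\Big)\cdot L^{n-1},
$$
where $c_1(\cE)$ on the right is the first Chern class. Thus $\mu(\cE)-\mu(\OO_X)$ is the usual slope divided by $L^n$. In characteristic zero the tensor product of slope semistable sheaves is slope semistable modulo torsion \cite[Theorem 3.1.4]{HL10}. Hence, if $\cE\otimes\cF\to\cG$ is a generically surjective map and $\cE,\cF,\cG$ are non-zero and torsion-free, then
\begin{equation}\label{e-tensor}
\mu_{\min}(\cG)\ge\mu_{\min}(\cE)+\mu_{\min}(\cF)-\mu(\OO_X).
\end{equation}

\begin{lem}\label{l-slope-normal}
If $(X,L)$ is a normal polarised variety of dimension $n\ge1$, then $-K_X\cdot L^{n-1}\le(n+1)L^n$. If $(X,L)$ is reduced and equidimensional of dimension $n\ge1$, then $\mu_{\max}(\OO_X)\le\frac{n+1}2$.
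\end{lem}
\begin{proof}
Let $X$ be normal and let $f\colon Y\to X$ be a resolution. By Kawamata--Viehweg vanishing, $h^0(K_Y+jf^*L)$ is a polynomial of degree $n$ in $j\ge1$. It is therefore non-zero for some $j\le n+1$, which gives the first claim. For the second claim, embed $\OO_X$ in the direct sum of the structure sheaves of the normalised components.
\end{proof}

\subsection{Bounded families}\label{ss-bounded}
A set of polarised schemes is \emph{bounded} if its members occur among the fibres of a flat projective morphism, with a relatively ample line bundle, over a scheme of finite type. Boundedness for schemes with sheaves, divisors, and so on is defined in the same way.

Let $\mathcal{B}(P,m)$ be the set of $(X,L)$ with Hilbert polynomial $P$ such that $L^j$ is very ample and has no higher cohomology for all $j\ge m$, where $m\ge1$. This set is bounded. Indeed, $L^m$ and $L^{m+1}$ embed $X$ into $\PP^{P(m)-1}\times\PP^{P(m+1)-1}$ with fixed Hilbert polynomial, and $L$ is the restriction of $\OO(-1,1)$. Conversely, a bounded set with Hilbert polynomial $P$ lies in some $\mathcal{B}(P,m)$.

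\subsection{Sequences}\label{ss-seq}
Fix a non-principal ultrafilter on $\N$. A statement holds \emph{for almost all $i$} if the set of $i$ for which it holds belongs to the ultrafilter. We identify sequences which agree for almost all $i$, and take bounds and limits in this sense. So a sequence of real numbers is bounded, or tends to $+\infty$, or tends to $-\infty$. A sequence in a finite set is constant.

Let $K$ be the ultrapower of $k$, which is an algebraically closed field. A sequence of $k$-points $t_i$ of a scheme of finite type is the same as a $K$-point. If $T$ is the closure of the image of this $K$-point, then every non-empty open subset of $T$ contains almost all $t_i$. Any finite collection of projective schemes, morphisms and sheaves over $K$ spreads out over such a $T$. We call its fibres over the $t_i$ its \emph{specialisation}.

A sequence of schemes, sheaves, and so on is \emph{bounded} if it is the specialisation of an object over $K$. Equivalently, almost all its terms lie in one bounded family. By generic flatness, generic base change and generic smoothness, specialisation preserves exact sequences, products of ideals with submodules, direct images, Hilbert polynomials, intersection numbers, normalisations and resolutions. We will therefore apply such constructions to bounded sequences by performing them over $K$.

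To prove that a set of polarised schemes is bounded, it is enough to prove that every sequence in it is bounded. This follows from \ref{ss-bounded}: an unbounded set contains either a sequence with distinct Hilbert polynomials, or a sequence with fixed Hilbert polynomial $P$ whose $i$-th term is not in $\mathcal{B}(P,i)$.

In the rest of this section, and in Sections 4--6, \emph{schemes, morphisms and sheaves are sequences, and the index $i$ is omitted}. They are not assumed to be bounded unless we say so. A \emph{constant} is a number independent of $i$.

\subsection{Known boundedness results}\label{ss-known}
We say that $\cF$ has \emph{uniform vanishing} if there is a constant $m_0$ such that, for almost all $i$, we have $H^j(\cF(m))=0$ for all $j>0$ and all $m\ge m_0$. Let $(Y,L)$ be a bounded polarised scheme.
\begin{enumerate}
\item[(B1)] A sheaf on $Y$ is bounded if and only if it has bounded Hilbert polynomial and uniform vanishing. It is then a quotient of $\OO_Y(-m)^{\oplus N}$ for some constants $m,N$; see \cite[\S1.7]{HL10}.
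\item[(B2)] A reduced equidimensional closed subscheme of $Y$ of bounded degree is bounded \cite[\S2]{G61}. Hence so is an effective Weil divisor of bounded degree, when $Y$ is normal.
\item[(B3)] Suppose $Y$ is normal of pure dimension $e\ge1$. Let $\cM$ be a reflexive sheaf with $c_e(\cM)$ and $c_{e-1}(\cM)$ bounded, and $\mu_{\max}(\cM)$ bounded from above. If $e\ge2$, assume also that $c_{e-2}(\cM)$ is bounded from below. Then $\cM$ is bounded; see \cite{Ma81} and \cite[Theorem 4.4]{L04}.
\end{enumerate}
We also need the following special case of \cite[Lemma 6.6]{BH22}.
\begin{enumerate}
\item[(B4)] Given $n$ and $v$, there is $r$ with the following property. Let $Y$ be a projective variety of dimension $n$ with canonical singularities. Let $N$ be a nef Cartier divisor such that $K_Y+N$ is ample and $(K_Y+N)^n<v$. Then $Y$ has a very ample divisor $H$ with $H^n\le r$ and $(K_Y+N)\cdot H^{n-1}\le r$.
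\end{enumerate}

\subsection{Normal images of bounded varieties}

\begin{lem}\label{l-image}
Assume Theorem \ref{t-normal} in dimension $e$. Let $g\colon V\to Z$ be a surjective morphism from a projective variety onto a normal polarised variety $(Z,L)$ of dimension $e$. If $V$ together with $M:=g^*L$ is bounded, then $(Z,L)$ is bounded.
\end{lem}
\begin{proof}
We may assume that $e\ge1$ and, after taking a resolution, that $V$ is smooth. Let $H$ be a bounded very ample divisor on $V$, and put $r=\dim V-e$. The intersection $V'$ of $r$ general members of $|H|$ is a smooth variety, generically finite over $Z$ of some degree $\delta\ge1$. We have $\delta L^e=M^e\cdot H^r$. The ramification formula gives
$$
\delta K_Z\cdot L^{e-1}\le K_{V'}\cdot M^{e-1}=(K_V+rH)\cdot H^r\cdot M^{e-1}.
$$
So $L^e$ and $K_Z\cdot L^{e-1}$ are bounded from above.
\end{proof}

\section{Failure of boundedness under weaker assumptions}

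The examples below show that both inequalities in Theorem \ref{t-main} are needed, and that the polarisation in Theorem \ref{t-normal} has to be Cartier.

\begin{exa}
Let $Z\subset\PP^2$ be the complete intersection of two curves of degree $a$. Put
$$
\cF_a=\OO(-a)\oplus I_Z(a),\qquad X_a=\Spec_{\PP^2}(\OO\oplus\cF_a),
$$
where $\cF_a$ is an ideal of square zero. Let $L$ be the pullback of $\OO(1)$. Then $X_a$ is irreducible and pure. The Koszul sequence
$$
0\to\OO(-a)\to\OO^{\oplus2}\to I_Z(a)\to0
$$
gives $h^0(X_a,L^m)=3h^0(\PP^2,\OO(m))$ for all $m\in\Z$. So the Hilbert function is independent of $a$. But $H^2(X_a,L^m)\ne0$ for $m\le a-3$, hence the $(X_a,L)$ are not bounded. Every non-zero ideal has degree at most $3$, while the ideal $I_Z(a)$ has slope $a+\frac32$.
\end{exa}

\begin{exa}
Let $X_g$ be the disjoint union of $g$ reduced points and a smooth curve of genus $g$, polarised in degree one. The Hilbert polynomial is $m+1$, and every one-dimensional ideal $I$ has $c_1(I)=1$ and $c_0(I)\le1$. These schemes are not bounded. The only condition of Theorem \ref{t-main} which fails is the bound on the degree of zero-dimensional ideals.
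\end{exa}

\begin{exa}
In \cite[\S5.3]{BH22}, Birkar and Hacon construct an unbounded set of lc Fano threefolds $X$ with fixed $(-K_X)^3$. Taking $L=-K_X$, we see that Theorem \ref{t-normal} is false for ample $\Q$-Cartier Weil divisors.
\end{exa}

\section{Direct images of bounded sheaves}

This section contains the inductive mechanism of the paper. Throughout, $(X,L)$ is a sequence of polarised schemes of dimension at most a constant $n$, and \emph{we assume Theorem \ref{t-normal} in dimensions $\le n$}.

\subsection{Tame sheaves}
Let $d\ge-1$ be an integer, and let $P$ be a sequence of polynomials of degree $\le n$. We say that $P$ is \emph{$d$-bounded} if its coefficients in degrees $\ge d$ are bounded. We write $P\preceq_d0$ if either $P$ is $d$-bounded, or its highest unbounded coefficient tends to $-\infty$. Directly from the definition:
\begin{equation}\label{e-order}
\begin{array}{l}
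\text{if $P\preceq_d0$ and $P'\preceq_d0$, then $P+P'\preceq_d0$;}\\
\text{if in addition $P+P'$ is $d$-bounded, then so are $P$ and $P'$.}
\end{array}
\end{equation}

A sheaf $\cF$ on $X$ is \emph{$d$-controlled} if $P_\cG\preceq_d0$ for every subsheaf $\cG\subseteq\cF$. When $d=-1$, we require in addition that every subsheaf with bounded Hilbert polynomial has uniform vanishing. We say that $\cF$ is \emph{$d$-tame} if it is $d$-controlled and $P_\cF$ is $d$-bounded.

\begin{lem}\label{l-tame}
Subsheaves and extensions of $d$-controlled sheaves are $d$-controlled. Extensions of $d$-tame sheaves are $d$-tame. The kernel, image and cokernel of a morphism between $d$-tame sheaves are $d$-tame.
\end{lem}
\begin{proof}
A subsheaf of an extension is an extension of subsheaves. So the first two claims follow from \eqref{e-order} and the long exact sequence of cohomology.

Let $\phi\colon\cF\to\cF'$ be a morphism of $d$-tame sheaves. Its kernel and image are $d$-controlled, and their Hilbert polynomials add up to $P_\cF$. By \eqref{e-order}, both are $d$-tame. A subsheaf of the cokernel has the form $\cG/\operatorname{im}\phi$ with $\cG\subseteq\cF'$, and its Hilbert polynomial is $P_\cG-P_{\operatorname{im}\phi}\preceq_d0$. If $d=-1$ and this polynomial is bounded, then $\cG$ and $\operatorname{im}\phi$ have uniform vanishing, and so does their quotient.
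\end{proof}

\subsection{Induced sheaves}
A sheaf on $X$ is \emph{induced} if it has the form $g_*\cM$, where $g\colon Y\to X$ is finite and $(Y,g^*L,\cM)$ is bounded. It is \emph{basic} if moreover $Y$ is the normalisation of a subvariety of $X$, and $\cM$ is torsion-free of rank one on $Y$.

\begin{lem}\label{l-basic}
Every induced sheaf has a filtration of constant length with basic quotients.
\end{lem}
\begin{proof}
We use induction on the dimension of $g_*\cM$. Over $K$, the sheaf $\cM$ has a finite filtration whose quotients are direct images of sheaves on normalisations of subvarieties of $\Supp\cM$. To see this, filter $\cM$ by ideal sheaves $I$ of subvarieties $V$, meaning $I\subseteq\OO_V$. If $\mathfrak c$ is the conductor of $V$, then $\mathfrak cI$ is a module over the normalisation, and $I/\mathfrak cI$ has smaller dimension.

So we may assume that $Y$ is a normal variety. Then $g$ factors through the normalisation $Z^\nu$ of $Z=g(Y)$, and $Z^\nu$ is bounded by Lemma \ref{l-image}. The direct image of $\cM$ on $Z^\nu$ is bounded by (B1). Thus we may assume that $Y=Z^\nu$. The torsion subsheaf of $\cM$ is dealt with by induction, and the torsion-free quotient has a filtration over $K$ with torsion-free quotients of rank one.
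\end{proof}

An $\OO_X$-submodule of an induced sheaf need not be induced. To study such submodules we introduce the following condition on $X$, for $d\ge0$.

\medskip
\noindent $U(d)$: \emph{for every induced sheaf there is a constant $N$ such that its stalk at each point of $X$ of dimension $\ge d$ is generated by $N$ elements.}
\medskip

Note that $U(n+1)$ is empty, and that $U(d)$ implies $U(d+1)$.

\begin{lem}\label{l-induced}
Let $d\ge-1$, and assume $U(d+1)$.

\emph{(i)} Every induced sheaf is $d$-tame.

\emph{(ii)} Let $g_*\cM$ be basic, and let $\cG\subseteq g_*\cM$ be a non-zero subsheaf such that $P_\cG$ is $d$-bounded. Then there is a non-zero bounded $\OO_Y$-submodule $\cM'\subseteq\cM$ such that
$$
\cQ:=g_*\cM'/(\cG\cap g_*\cM')
$$
has dimension $\le d$ and $c_d(\cQ)$ is bounded.
\end{lem}
\begin{proof}
We prove both statements by induction on the dimension $e$ of the induced sheaf. Induced sheaves have bounded Hilbert polynomials. By Lemmas \ref{l-tame} and \ref{l-basic}, it is enough to consider a basic sheaf $g_*\cM$ of dimension $e$. Let $\cG\subseteq g_*\cM$ be any non-zero subsheaf.\\

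\emph{Step 1.}
For each non-zero bounded submodule $\cM'\subseteq\cM$, define $\cQ$ as in (ii). Since $g_*\cM$ is torsion-free of rank one on $g(Y)$, we have $\dim\cQ<e$. Choose $\cM'$ so that $q:=\dim\cQ$ is as small as possible. Let $\cG''$ be the image of $\cG$ in $g_*(\cM/\cM')$. The latter sheaf is induced and has dimension $<e$, so $\cG''$ is $d$-controlled. Moreover,
\begin{equation}\label{e-split}
P_\cG=P_{\cM'}-P_\cQ+P_{\cG''}.
\end{equation}
Suppose that $q\ge\max\{d,0\}$ and that $c_q(\cQ)$ is unbounded. Then $-P_\cQ\preceq_d0$, and $P_\cQ$ is not $d$-bounded. By \eqref{e-order}, $P_\cG\preceq_d0$ and $P_\cG$ is not $d$-bounded, so there is nothing more to prove about $\cG$. From now on we exclude this case.\\

\emph{Step 2.}
We show that $q\le d$. Suppose that $q\ge d+1$. Then $c_q(\cQ)$ is bounded, by Step 1. By $U(d+1)$, there is a constant $N\ge c_q(\cQ)$ such that $g_*\OO_Y$ is generated by $N$ elements at every point of dimension $q$.

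Let $\xi_1,\dots,\xi_s$ be the $q$-dimensional points of $\Supp\cQ$. Let $C\subset Y$ be the closure of $\bigcup_j g^{-1}(\xi_j)$, with its reduced structure. Then $C$ has pure dimension $q<e$ and degree at most $N^2$. So $C$ is bounded, by (B2).

Let $\xi$ be one of the $\xi_j$, and put $B=(g_*\OO_Y)_\xi$. The stalk of $g_*I_C$ at $\xi$ is the Jacobson radical of $B$. As $B/\mathfrak m_\xi B$ has length at most $N$, the $N$-th power of this radical lies in $\mathfrak m_\xi B$. Also $\mathfrak m_\xi^N\cQ_\xi=0$, because $\cQ_\xi$ has length at most $N$. Therefore
$$
g_*(I_C^{N^2}\cM')_\xi\subseteq\mathfrak m_\xi^N(g_*\cM')_\xi\subseteq\cG_\xi.
$$
The submodule $I_C^{N^2}\cM'$ is non-zero and bounded. Using it in place of $\cM'$ replaces $\cQ$ by a subsheaf which vanishes at all the $\xi_j$. This contradicts the minimality of $q$.\\

\emph{Step 3.}
We now know that $\dim\cQ\le d$ and that $c_d(\cQ)$ is bounded. This gives (ii). It also shows that $P_\cQ$ is $d$-bounded, so $P_\cG\preceq_d0$ by \eqref{e-split}.

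Finally, assume that $d=-1$ and that $P_\cG$ is bounded. Then $\cQ=0$, and we have an exact sequence
$$
0\to g_*\cM'\to\cG\to\cG''\to0.
$$
The first term has uniform vanishing by (B1). The last term has uniform vanishing because it is $(-1)$-controlled with bounded Hilbert polynomial. Hence $\cG$ has uniform vanishing.
\end{proof}

\subsection{A criterion for boundedness}

\begin{prop}\label{p-criterion}
Suppose that, for every $d\ge-1$, the condition $U(d+1)$ implies that $\OO_X$ is $d$-tame. Then $(X,L)$ is bounded.
\end{prop}
\begin{proof}
\emph{Step 1.}
Let $d\ge0$ and assume $U(d+1)$. We prove $U(d)$, by induction on the dimension of the induced sheaf.

The number of generators is subadditive in filtrations. So by Lemma \ref{l-basic} it is enough to treat a basic sheaf $g_*\cM$, where $g\colon Y\to X$ is the normalisation of a subvariety $Z$. By (B1), $\cM$ is a quotient of $\OO_Y(-m)^{\oplus N}$ for constants $m,N$. Hence it is enough to treat $g_*\OO_Y$.

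The sheaf $\OO_X$ is $d$-tame by assumption, and $g_*\OO_Y$ is $d$-tame by Lemma \ref{l-induced}(i). The image of $\OO_X\to g_*\OO_Y$ is $\OO_Z$, which is then $d$-tame by Lemma \ref{l-tame}. Apply Lemma \ref{l-induced}(ii) to $\OO_Z\subseteq g_*\OO_Y$. We get a non-zero bounded ideal $J\subseteq\OO_Y$ such that $(\OO_Z+g_*J)/\OO_Z$ has bounded length at all points of dimension $\ge d$. Consider the filtration
$$
0\subset\OO_Z\subseteq\OO_Z+g_*J\subseteq g_*\OO_Y.
$$
The first quotient has one generator, and we have just bounded the second. The third is a quotient of the induced sheaf $g_*(\OO_Y/J)$, which has smaller dimension, so the induction hypothesis applies to it. This proves $U(d)$.\\

\emph{Step 2.}
Starting from $U(n+1)$, we obtain $U(0)$. Thus $\OO_X$ is $(-1)$-tame. In particular it has bounded Hilbert polynomial and uniform vanishing.

We restore the index $i$ for a moment. Let $m_i\ge1$ be the least integer such that $H^1(X_i,I_\Sigma(m))=0$ for all $m\ge m_i$ and all subschemes $\Sigma\subseteq X_i$ of length $\le2$. It exists by Serre vanishing in families. If $m_i>1$, choose $\Sigma_i$ with $H^1(X_i,I_{\Sigma_i}(m_i-1))\neq0$; otherwise let $\Sigma_i$ be empty. The $I_{\Sigma_i}$ form a subsheaf of $\OO_X$ with bounded Hilbert polynomial, so they have uniform vanishing. Hence $m_i$ is bounded.

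It follows that $L^m$ is very ample for all $m$ beyond a constant. By \ref{ss-bounded}, $(X,L)$ is bounded.
\end{proof}

\subsection{Contractions of bounded schemes}
Our first application of the criterion makes no assumption on the Hilbert polynomial of $X$.

\begin{prop}\label{p-contraction}
Let $f\colon G\to X$ be a morphism from a projective scheme, with $f_*\OO_G=\OO_X$. If $G$ together with $M:=f^*L$ is bounded, then $(X,L)$ is bounded.
\end{prop}
\begin{proof}
Let $d\ge-1$ and assume $U(d+1)$. Call a bounded sheaf $\cM$ on $G$ \emph{good} if $R^jf_*\cM$ is $d$-tame for every $j$. We will show that all bounded sheaves are good. Then $\OO_X=f_*\OO_G$ is $d$-tame, and Proposition \ref{p-criterion} applies.

By Lemma \ref{l-tame} and the long exact sequence of direct images, if two terms of a short exact sequence over $K$ are good, then so is the third. We use Grothendieck's d\'evissage \cite[3.1.2]{EGA} over $K$. It reduces us to finding, for each bounded subvariety $V\subseteq G$, one good $\OO_V$-module of generic rank one.

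Take a bounded resolution $\rho\colon V'\to V$ and a bounded ample divisor $H$ on $V'$. Put $\cM=\rho_*\OO_{V'}(K_{V'}+H)$. By relative Kodaira vanishing for $\rho$ and for $f\rho$, we have $R^jf_*\cM=0$ for $j>0$. Let
$$
V'\overset{h}\longrightarrow S\overset{g}\longrightarrow X
$$
be the Stein factorisation of $f\rho$. The variety $S$ is normal, so $(S,g^*L)$ is bounded by Lemma \ref{l-image}. Put $\cN=h_*\OO_{V'}(K_{V'}+H)$. Then
$$
H^j(S,\cN(m))=H^j(V',K_{V'}+H+m\rho^*M).
$$
As $M$ is nef, this vanishes for $j>0$ and $m\ge0$. As $V',H,M$ are bounded, $P_\cN$ is bounded. So $\cN$ is bounded by (B1). Thus $f_*\cM=g_*\cN$ is induced, and it is $d$-tame by Lemma \ref{l-induced}.
\end{proof}

\section{Boundedness of normal polarised varieties}

In this section we prove Theorem \ref{t-normal}. Afterwards the results of Section 4 hold unconditionally.

\subsection{A bounded resolution}

\begin{lem}\label{l-resolution}
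Let $(X,L)$ be a normal polarised variety of constant dimension $n\ge1$, with $L^n$ and $K_X\cdot L^{n-1}$ bounded from above. Then there is a resolution $f\colon Y\to X$ such that $Y$ together with $f^*L$ is bounded.
\end{lem}
\begin{proof}
Let $X'\to X$ be the canonical modification, which exists by \cite{BCHM10}; see \cite[Theorem 1.31]{Ko13}. So $X'$ has canonical singularities and $K_{X'}$ is ample over $X$. Let $L'$ be the pullback of $L$.

Each $K_{X'}$-negative extremal ray contains a curve $C$ with $-K_{X'}\cdot C\le2n$ \cite[Theorem 3.7]{KM98}. This curve is not contracted over $X$, so $L'\cdot C\ge1$. Hence $K_{X'}+2nL'$ is nef. Since $K_{X'}+tL'$ is ample for large $t$, the divisor $A:=K_{X'}+3nL'$ is ample. The number
$$
A\cdot L'^{\,n-1}=K_X\cdot L^{n-1}+3nL^n
$$
is bounded. By \cite[Theorem 1.6.1]{Laz04}, so is
$$
A^n\le\frac{(A\cdot L'^{\,n-1})^n}{(L^n)^{n-1}}.
$$
By (B4), there is a very ample divisor $H'$ on $X'$ with $H'^{\,n}$ and $A\cdot H'^{\,n-1}$ bounded. So $(X',H')$ is bounded. By Lemma \ref{l-slope-normal}, $L'\cdot H'^{\,n-1}$ is bounded too.

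Take a bounded resolution $\pi\colon Y\to X'$ and a bounded very ample divisor $H$ on $Y$. Put $M=\pi^*L'$. There is a constant $a$ such that $a\pi^*H'-H$ is linearly equivalent to an effective divisor. Since $M$, $H$ and $\pi^*H'$ are nef,
$$
M\cdot H^{n-1}\le a^{n-1}L'\cdot H'^{\,n-1}.
$$
By Kodaira vanishing, $h^0(K_Y+M+jH)$ is a polynomial of degree $n$ in $j\ge1$. So $K_Y+M+jH\sim D\ge0$ for some $1\le j\le n+1$. The divisor $D$ has bounded degree, hence is bounded by (B2). Therefore $M\sim D-K_Y-jH$ is bounded.
\end{proof}

\subsection{Proof of \ref{t-normal}}

\begin{proof}[Proof of Theorem \ref{t-normal}]
We use induction on $n$, the case of a point being trivial. Take a sequence $(X,L)$ as in the theorem. Let $f\colon Y\to X$ be given by Lemma \ref{l-resolution}, put $M=f^*L$, and let $H$ be a bounded very ample divisor on $Y$.\\

\emph{Step 1.}
For every constant $j\ge0$ the divisor $jM+H$ is ample. Ampleness is an open condition, so the same is true over $K$. Thus $M$ is nef over $K$, and it is big because $M^n>0$. So there are a constant $m_0$ and a bounded effective divisor $G$ such that
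$$
m_0M\sim K_Y+(n+2)H+G.
$$
For $m\ge m_0$, the divisor $mM-G$ is the sum of $K_Y+(n+2)H$ and a nef divisor. By Kodaira vanishing and Castelnuovo--Mumford regularity, it is very ample and has no higher cohomology. Therefore $|mM|$ embeds $Y\setminus\Supp G$, and the restriction
$$
H^0(Y,mM)\to H^0(G,mM|_G)
$$
is surjective. Here $G$ carries its possibly non-reduced scheme structure.\\

\emph{Step 2.}
If $G\ne0$, let $G\to W\to X$ be the Stein factorisation of $f|_G$. The scheme $W$ has dimension at most $n-1$, so Proposition \ref{p-contraction} applies to $G\to W$ by induction. Thus $W$, polarised by the pullback of $L$, is bounded. Hence $mM|_G$ is globally generated for all $m$ beyond a constant.

By Step 1, the same holds for $mM$, and then for $L^m$, because $f_*\OO_Y=\OO_X$. For a large constant $m$, the bundles $L^m$ and $L^{m+1}$ therefore define a morphism
$$
\phi\colon X\to\PP^N\times\PP^{N'}
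$$
which is finite and birational onto its image. The numbers $N,N'$ are bounded because $Y$ and $M$ are. The image has degree $(2m+1)^nL^n$ with respect to $\OO(1,1)$, so it is bounded by (B2). Since $X$ is its normalisation and $L=\phi^*\OO(-1,1)$, the pair $(X,L)$ is bounded.
\end{proof}

\section{Boundedness of polarised schemes}

In this section we prove Theorem \ref{t-main} by checking the hypothesis of Proposition \ref{p-criterion}. The nilpotent part of $\OO_X$ is not given to us inside an induced sheaf. We will cut it into torsion-free pieces on reduced subschemes, and compare each piece with a sheaf on the normalisation.

\subsection{Preparations}\label{ss-setup}
Let $(X,L)$ be a polarised scheme of bounded dimension. In this subsection and the next, $S\subseteq X$ is a reduced closed subscheme of pure dimension $e\ge1$, with normalisation $\nu\colon\bar S\to S$, such that
\begin{itemize}
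\item $(\bar S,\nu^*L)$ is bounded, and
\item $c_{e-1}(\OO_S)$ is bounded from below.
\end{itemize}
Then $\delta:=c_{e-1}(\nu_*\OO_{\bar S}/\OO_S)$ is bounded, and so is $c_{e-1}(\OO_S)$.

``In codimension one'' means at all points of dimension $\ge e-1$. A sheaf on $S$ is \emph{torsion-free} if it is zero or pure of dimension $e$. For such a sheaf $\cG$ we put $\bar\cG=(\nu^*\cG)^{**}$, so that $\cG\subseteq\nu_*\bar\cG$. If $C$ is an effective Weil divisor on $\bar S$, then $\bar\cG(-C)$ is the reflexive subsheaf of sections of $\bar\cG$ vanishing along $C$.

\begin{lem}\label{l-compare}
\emph{(i)} There is a bounded effective Weil divisor $C$ on $\bar S$ such that $\nu_*\bar\cG(-C)\subseteq\cG$ in codimension one, for every torsion-free $\cG$.

\emph{(ii)} Let $\cG\neq0$ be torsion-free of bounded degree. Then each of $c_{e-1}$, $\mu_{\max}$ and $\mu_{\min}$ changes by a bounded amount on passing from $\cG$ to $\bar\cG$.

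\emph{(iii)} There are constants $m,N$ and a map $\OO_S(-m)^{\oplus N}\to\nu_*\OO_{\bar S}$ which is surjective in codimension one.
\end{lem}
\begin{proof}
(i) Let $A$ be the local ring of $S$ at a point of dimension $e-1$. Let $B$ be its normalisation, $\mathfrak c$ the conductor, and $l$ the length of $B/A$. Since $\mathfrak c$ is the annihilator of $B/A$, the module $A/\mathfrak c$ embeds in $(B/A)^{\oplus l}$. So $B/\mathfrak c$ has length at most $l+l^2$ over $A$. Thus the conductor defines a divisor $C$ of degree at most $\delta+\delta^2$, which is bounded by (B2). At the given point $\bar\cG=B\cG$, hence $\mathfrak c\bar\cG=\mathfrak c\cG\subseteq\cG$.

(ii) By (i), $c_{e-1}(\nu_*\bar\cG/\cG)\le c_e(\cG)\deg C$, which gives the claim for $c_{e-1}$. Saturated subsheaves $\cF$ of $\bar\cG$ correspond bijectively to the saturated subsheaves $\nu_*\cF\cap\cG$ of $\cG$. Under this correspondence, subsheaves and quotients keep their degree, and their $c_{e-1}$ changes by at most $c_{e-1}(\nu_*\bar\cG/\cG)$.

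(iii) The fibre of $\nu$ over a point $\xi$ of dimension $\ge e-1$ is a closed subscheme of $\bar S\times_k\kappa(\xi)$ of degree at most $\delta+1$. Choose a constant $r$ with $\nu^*L^r$ very ample, and let $m=r(\delta+1)$. Then $H^0(\bar S,\nu^*L^m)\otimes_k\kappa(\xi)$ surjects onto the sections on the fibre. Take a basis of $H^0(\bar S,\nu^*L^m)$ and apply Nakayama's lemma.
\end{proof}

The next lemma replaces an $\OO_S$-submodule by an $\OO_{\bar S}$-submodule at a bounded cost. It uses the standard fact that a large gap in a Harder--Narasimhan filtration forces invariance under twisted endomorphisms; compare \cite[\S3]{S94}.

\begin{lem}\label{l-gap}
Assume $e\ge2$. Let $\cN$ be a sheaf on $\bar S$ which is pure of dimension $e-1$ and has bounded degree. Then there are an $\OO_{\bar S}$-submodule $\cK'\subseteq\cN$ and a constant $b$ such that
$$
c_{e-2}(\cK)\le c_{e-2}(\cK')+b
$$
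for every $\OO_S$-submodule $\cK\subseteq\nu_*\cN$.
\end{lem}
\begin{proof}
Let $a$ be the degree of $\cN$, and choose a constant $r$ with $\nu^*L^r$ very ample. The Harder--Narasimhan filtration of the $\OO_S$-module $\nu_*\cN$ has at most $a$ slopes. So there is $t\in[0,a(r+1)]$ such that none of them lies in $[t,t+r]$. Let $\cK'$ be the step of the filtration made of the slopes $>t+r$. Then all slopes of $\cR:=\nu_*\cN/\cK'$ are $<t$.

A section $s$ of $\nu^*L^r$ gives an $\OO_S$-linear map $\cK'\to\cR(r)$. Comparing slopes, this map is zero. So if $\tau$ is a local generator of $L^r$ on $S$, then $\cK'$ is stable under all the functions $s/\tau$. These functions generate $\nu_*\OO_{\bar S}$ as an $\OO_S$-algebra, because $\nu$ is finite and $\nu^*L^r$ is very ample. Hence $\cK'$ is an $\OO_{\bar S}$-submodule.

All slopes of $\cK'$ are positive, so every quotient of $\cK'$ has $c_{e-2}\ge0$. Thus $c_{e-2}(\cK\cap\cK')\le c_{e-2}(\cK')$. The image of $\cK$ in $\cR$ has $c_{e-2}\le ta$. So we can take $b=a^2(r+1)$.
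\end{proof}

\subsection{Torsion-free sheaves}
Call a torsion-free sheaf $\cG$ on $S$ or on $\bar S$ \emph{moderate} if it is zero, or if $c_e(\cG)$ and $c_{e-1}(\cG)$ are bounded and $\mu_{\max}(\cG)$ is bounded from above. By Lemma \ref{l-compare}(ii), if $\cG$ is moderate on $S$, then $\bar\cG$ is moderate on $\bar S$.

\begin{lem}\label{l-moderate}
Let $\cG$ be a moderate sheaf on $S$.

\emph{(i)} If $e\ge2$, then $c_{e-2}(\cG)$ is bounded from above.

\emph{(ii)} If $e=1$, or if $e\ge2$ and $c_{e-2}(\cG)$ is bounded, then $\bar\cG$ is bounded.

\emph{(iii)} If $-1\le d\le e-2$ and $U(d+1)$ holds for $X$, then $\cG$ is $d$-controlled.
\end{lem}
\begin{proof}
(i) First let $\cM$ be a moderate sheaf on $\bar S$. If $c_{e-2}(\cM)$ tended to $+\infty$, then so would $c_{e-2}(\cM^{**})$. But then $\cM^{**}$ would be bounded by (B3), which is absurd. So the claim holds on $\bar S$.

Now take $C$ as in Lemma \ref{l-compare}, and put $\cN=\bar\cG/\bar\cG(-C)$. Since $\bar\cG(-C)$ is reflexive, $\cN$ is zero or pure of dimension $e-1$, and its degree is bounded. Let $\cK$ be the image of $\cG$ in $\nu_*\cN$. The kernel of $\cG\to\cK$ is a subsheaf of $\nu_*\bar\cG(-C)$ which agrees with it in codimension one. Hence
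$$
c_{e-2}(\cG)\le c_{e-2}(\bar\cG(-C))+c_{e-2}(\cK).
$$
Take $\cK'$ and $b$ from Lemma \ref{l-gap}, both zero if $\cN=0$. Let $\cM\subseteq\bar\cG$ be the preimage of $\cK'$. We obtain $c_{e-2}(\cG)\le c_{e-2}(\cM)+b$. The sheaf $\cM$ is an $\OO_{\bar S}$-module between $\bar\cG(-C)$ and $\bar\cG$, so it is moderate. The first paragraph finishes the proof.\\

(ii) If $e=1$, apply (B3). Assume $e\ge2$. Lemma \ref{l-compare}(iii) gives a map
$$
\phi\colon\cG(-m)^{\oplus N}\to\nu_*\bar\cG
$$
which is surjective in codimension one. So $c_e(\ker\phi)$ and $c_{e-1}(\ker\phi)$ are bounded. As $\ker\phi$ is a subsheaf of $\cG(-m)^{\oplus N}$, it is moderate. By (i), $c_{e-2}(\ker\phi)$ is bounded from above. Therefore
$$
c_{e-2}(\bar\cG)\ge c_{e-2}(\operatorname{im}\phi)=Nc_{e-2}(\cG(-m))-c_{e-2}(\ker\phi)
$$
is bounded from below. By (B3), $\bar\cG$ is bounded.\\

(iii) Let $\cF\subseteq\cG$ be a subsheaf. Then $c_e(\cF)$ is bounded, and $c_{e-1}(\cF)$ is bounded from above. If $c_{e-1}(\cF)$ tends to $-\infty$, then $P_\cF\preceq_d0$ and $P_\cF$ is unbounded, so nothing more is required. Otherwise $\cF$ is moderate. In the same way, using (i), we may assume that $c_{e-2}(\cF)$ is bounded if $e\ge2$. Then $\nu_*\bar\cF$ is induced, by (ii). So its subsheaf $\cF$ is $d$-controlled, by Lemma \ref{l-induced}.
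\end{proof}

\subsection{Reduction to reduced supports}
Here we use the multiplication of $\OO_X$ to bound the slopes of the nilpotent layers.

\begin{lem}\label{l-layers}
Let $(X,L)$ be a polarised scheme of bounded dimension, let $e\ge1$, and assume that $\OO_X$ is $(e-1)$-tame. Let $\cF$ be a pure sheaf of dimension $e$ on $X$, with $c_e(\cF)$ and $c_{e-1}(\cF)$ bounded and $\mu_{\max}(\cF)$ bounded from above.

Then the reduced support $S$ of $\cF$ satisfies the assumptions of \ref{ss-setup}. Moreover, $\cF$ has a filtration of constant length whose quotients are moderate sheaves on $S$.
\end{lem}
\begin{proof}
\emph{Step 1.}
Suppose that a quotient $\OO_X/I$ has dimension $e$ and bounded degree. Then $P_I$ is $e$-bounded and $P_I\preceq_{e-1}0$, so $c_{e-1}(I)$ is bounded from above. Hence
\begin{equation}\label{e-quot}
c_{e-1}(\OO_X/I)\ \text{ is bounded from below.}
\end{equation}
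The degree of $S$ is at most $c_e(\cF)$. So \eqref{e-quot} applies to $\OO_S$, and to $\OO_V$ for each component $V$ of $S$. For the normalisation $\bar V$ we have
$$
-\tfrac12K_{\bar V}\cdot L^{e-1}=c_{e-1}(\OO_{\bar V})\ge c_{e-1}(\OO_V).
$$
So $\bar V$ is bounded by Theorem \ref{t-normal}. The number of components is bounded, and the first claim follows.\\

\emph{Step 2.}
Let $J\subseteq I_S$ be the annihilator of $\cF$. At a generic point $\xi$ of $S$, the module $(\OO_X/J)_\xi$ embeds in $\cF_\xi^{\oplus l}$, where $l$ is the length of $\cF_\xi$. So $\OO_X/J$ has degree at most $c_e(\cF)^2$.

Let $\cE$ be the quotient of $I_S/(I_S^2+J)$ by its largest subsheaf of dimension $<e$. It is torsion-free on $S$ and has bounded degree. A pure $e$-dimensional quotient of $\cE$ has the form $I_S/I$ with $J\subseteq I$, and
$$
c_{e-1}(I_S/I)=c_{e-1}(\OO_X/I)-c_{e-1}(\OO_S).
$$
By \eqref{e-quot}, either $\cE=0$ or $\mu_{\min}(\cE)$ is bounded from below.\\

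\emph{Step 3.}
Let $\cF^j$ be the saturation of $I_S^j\cF$ in $\cF$, and put $\cG_j=\cF^j/\cF^{j+1}$. We have $\cF^j=0$ for $j\ge c_e(\cF)$, and $I_S\cF^j\subseteq\cF^{j+1}$. So each $\cG_j$ is a torsion-free sheaf on $S$ of bounded degree. Multiplication gives generically surjective maps
$$
\cE\otimes\cG_j\to\cG_{j+1},
$$
and these induce generically surjective maps $\bar\cE\otimes\bar\cG_j\to\bar\cG_{j+1}$.

The assumptions on $\cF$ bound $\mu_{\min}(\cF)$ from below, hence also $\mu_{\min}(\cG_0)$. Now apply \eqref{e-tensor} on each component of $\bar S$, together with Lemma \ref{l-compare}(ii). By induction on $j$, we find that $\mu_{\min}(\cG_j)$ is bounded from below whenever $\cG_j\ne0$.

In particular each $c_{e-1}(\cG_j)$ is bounded from below. Their sum is $c_{e-1}(\cF)$, so each of them is bounded. Together with the lower bound on $\mu_{\min}(\cG_j)$, this bounds $\mu_{\max}(\cG_j)$ from above. Thus every $\cG_j$ is moderate.
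\end{proof}

\subsection{Proof of \ref{t-main}}

\begin{proof}[Proof of Theorem \ref{t-main}]
\emph{Step 1.}
Take a sequence $(X,L)$ in $\mathcal{S}(P,c)$, and put $n=\deg P$. Let $T_e\subseteq\OO_X$ be the largest subsheaf of dimension $\le e$, and put $\cF_e=T_e/T_{e-1}$ for $0\le e\le n$. Each $\cF_e$ is zero or pure of dimension $e$.

A non-zero subsheaf of $\cF_e$ has the form $\cG=I/T_{e-1}$, where $I$ is an ideal of dimension $e$. Since $c_{e-1}(T_{e-1})\ge0$, we get
$$
c_e(\cG)\le c\quad\text{and}\quad c_{e-1}(\cG)\le c.
$$
So $\mu_{\max}(\cF_e)$ is bounded from above when $e\ge1$ and $\cF_e\neq0$. It also follows that $\cF_e$ is $d$-controlled for all $d\ge e-1$. In the case $e=0$, $d=-1$, we use here that sheaves of finite length have no higher cohomology.\\

\emph{Step 2.}
We claim that, for each $d\ge-1$, the condition $U(d+1)$ implies that all the $\cF_e$ are $d$-controlled. We use descending induction on $d$. For $d\ge n-1$ the claim holds by Step 1.

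Assume $U(d+1)$. By Step 1, we only need to consider $\cF_e\ne0$ with $e\ge d+2$. Since $e-1>d$ and $U(e)$ holds, the induction hypothesis shows that all of $\cF_0,\dots,\cF_n$ are $(e-1)$-controlled. Their Hilbert polynomials add up to $P$. By \eqref{e-order} and Lemma \ref{l-tame}, these sheaves and $\OO_X$ are all $(e-1)$-tame.

So Lemma \ref{l-layers} applies to $\cF_e$, and gives a filtration of constant length with moderate quotients. These quotients are $d$-controlled by Lemma \ref{l-moderate}(iii). Hence so is $\cF_e$, and the claim is proved.\\

\emph{Step 3.}
By Step 2, $U(d+1)$ implies that $\OO_X$ is $d$-controlled. Its Hilbert polynomial is fixed, so it is then $d$-tame. By Proposition \ref{p-criterion}, $(X,L)$ is bounded. Thus $\mathcal{S}(P,c)$ is bounded by \ref{ss-seq}, and the existence of $m_0$ follows from \ref{ss-bounded}.\\

\emph{Step 4.}
We prove the converse. A bounded family has finitely many Hilbert polynomials. If no $c$ works for it, then there are a bounded sequence $(X,L)$ and a sequence of ideals $I$, of some dimension $e$, such that $c_e(I)$ or $c_{e-1}(I)$ tends to $+\infty$.

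Over $K$, choose a filtration of $\OO_X$ whose quotients $\cM_j$ are torsion-free of rank one on subvarieties. It induces a filtration of $I$ with quotients $\cG_j\subseteq\cM_j$. If $\cG_j\ne0$, then $\dim\cM_j=\dim\cG_j\le e$ and $\dim(\cM_j/\cG_j)<e$. So $c_e(\cG_j)=c_e(\cM_j)$ and $c_{e-1}(\cG_j)\le c_{e-1}(\cM_j)$. Summing over $j$ bounds $c_e(I)$ and $c_{e-1}(I)$ from above, a contradiction.
\end{proof}

\subsection{Proofs of \ref{c-pure} and \ref{c-deg}}
We now return from sequences to individual schemes.

\begin{proof}[Proof of Corollary \ref{c-pure}]
Let $a=c_n(\OO_X)$, which is determined by $P$. Every non-zero ideal $I$ has dimension $n$, and satisfies $c_n(I)\le a$ and $c_{n-1}(I)\le a|\mu|$. Apply Theorem \ref{t-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-deg}]
Let $(X,L)$ be a fibre, and put $n=\deg P$. If $n=0$, then Theorem \ref{t-main} applies directly, so assume $n\ge1$. The scheme $X$ is pure, being a Cartier divisor on a normal variety. By Corollary \ref{c-pure}, it is enough to show that $\mu_{\max}(\OO_X)\le\frac{n+1}2$.

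Shrinking $T$, we may assume that $X=\sum m_VV$ is the divisor of a function $u$. Let $N$ be a common multiple of the $m_V$, and put
$$
F^a=\OO_{\mathcal X}\big(-\lceil\tfrac aNX\rceil\big).
$$
Then $F^aF^b\subseteq F^{a+b}$ and $F^{aN}=u^a\OO_{\mathcal X}$, and $F^1$ is the ideal of $X_{\rm red}$. So $\OO_X$ has a filtration with quotients $F^a/F^{a+1}$, for $0\le a<N$. Each quotient is torsion-free on $X_{\rm red}$. It has rank one along $V$ if $am_V/N\in\Z$, and rank zero otherwise. Hence it embeds in a direct sum of torsion-free sheaves $\cG_V$ of rank one, on those components $V$ for which $am_V/N\in\Z$.

For such $V$, the rule
$$
h_1\otimes\dots\otimes h_N\mapsto\frac{h_1\cdots h_N}{u^a}\Big|_V
$$
defines a non-zero map $\cG_V^{\otimes N}\to\OO_V$. So the reflexive pullback of $\cG_V$ to the normalisation $\bar V$ is $\OO_{\bar V}(D)$ with $D\cdot L^{n-1}\le0$. By Lemma \ref{l-slope-normal},
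$$
\mu_{\max}(\cG_V)\le\mu(\OO_{\bar V}(D))\le\mu(\OO_{\bar V})\le\frac{n+1}2.
$$
An upper bound on $\mu_{\max}$ passes to subsheaves and extensions, so the same bound holds for $\OO_X$.
\end{proof}

\end{document}
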